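# The image of the reduction map for crystalline representations with $G$-structure

Claude

*Autonomous unpublished manuscript*

**Abstract**

Kisin's functor attaches a crystal, its reduction, to every lattice in a crystalline representation. For a reductive group $G$ and an arbitrary cocharacter $\mu$, we prove that the reductions of crystalline representations with $G$-structure of Hodge type $\mu$ are exactly the $G$-crystals of type $\leq\mu$. All of them lift over any tamely ramified field of large enough degree, and this degree must grow exponentially with $\mu$, already in rank two. Under a mild condition on $p$, we also determine all the maps on a finite set of lattices which are restrictions of a reduction map.

# 1 Introduction

## 1.1 The problem

Let $\mathbb F$ be an algebraically closed field of characteristic $p$, let $W=W(\mathbb F)$ with Frobenius $\sigma$, and let $K_0=W[\frac1p]$. Let $G$ be a connected reductive group over $\mathbb Z_p$. A $G$-crystal is an element $b\in G(K_0)$, taken up to $\sigma$-conjugation by $G(W)$. Its type is the dominant cocharacter $\nu$ such that $b\in G(W)\nu(p)G(W)$.

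Let $K$ be a finite extension of $K_0$ and let $\rho:\mathrm{Gal}_K\to G(\mathbb Z_p)$ be crystalline. The Kisin module of $\rho$ [13], taken modulo $u$, is a $G$-crystal, called the reduction of $\rho$. For the Tate module of a $p$-divisible group, it is the Dieudonné module of the special fiber. Varying the lattice, and enlarging $K$ when needed, one gets a map
$$\mathrm{red}:G(\mathbb Q_p)/G(\mathbb Z_p)\to G(K_0)/G(W).$$
Peche Irissarry [17] studied this map in order to understand how special cycles on Shimura varieties reduce modulo $p$. She computed it when $\rho$ is abelian and ordinary. For a general $\rho$ of Hodge type $\mu$, she showed that its values are crystals of type $\leq\mu$ [17, Proposition 4.24].

We study the converse: which crystals lift, over which fields, and which maps are reduction maps? The closest earlier results are the following.

- Fontaine and Rapoport [10] solved the problem up to isogeny: an isocrystal satisfying Mazur's inequality has an admissible filtration of type $\mu$, defined over $K_0$.
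- Crystals with small weights lift over $K_0$, by the deformation theory of $p$-divisible groups or by Fontaine–Laffaille theory [9].
- For every $\mu$, Gleason [12] proved that the specialization map from the moduli space of $p$-adic shtukas to the affine Deligne–Lusztig variety is surjective. On classical points this map is the reduction, see [16]. Only the classical points give crystalline representations, however. If $\mu$ is not minuscule, they satisfy a differential equation, Griffiths transversality, which a general shtuka does not.

Over an unramified base, this differential equation is known to restrict the shape of Kisin modules; see for instance [2].

## 1.2 The results

We fix a closed embedding $G\subset \mathrm{GL}_d$ and a Borel pair $T\subset B$ of $G$ over $\mathbb Z_p$. For a dominant cocharacter $\mu$, we denote by $\rho_\mu:\mathrm{Gal}_K\to T(\mathbb Z_p)$ the ordinary abelian crystalline representation of Hodge type $\mu$ (see 2.3). Our main result is:

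**Theorem 1.1.** *There is a constant $C$, depending only on $p$ and $G\subset\mathrm{GL}_d$, with the following property. Let $h\geq1$, let $\mu$ be a dominant cocharacter with weights in $[-h,h]$, and let $K/K_0$ be tamely ramified of degree $e\geq p^{Ch^4}$. Then a $G$-crystal is the reduction of a crystalline representation $\rho:\mathrm{Gal}_K\to G(\mathbb Z_p)$ of Hodge type $\mu$ if and only if its type is $\leq\mu$. Moreover, one can take $\rho\equiv\rho_\mu \bmod p^h$.*

There is no condition on $p$ or on the size of $\mu$, and one field works for all crystals of type $\leq\mu$. For $G=\mathrm{GL}_d$, in the language of [4], every $F$-crystal over $\mathbb F$ lifts to a prismatic $F$-crystal with the same Hodge numbers over a tame extension of $W$.

In contrast with the theorem of Fontaine and Rapoport, a very large amount of ramification is unavoidable.

**Theorem 1.2.** *Let $b$ be a crystal of rank two and type $(h,0)$ whose smaller Newton slope $s$ satisfies $0<s\leq \frac h{4p}$. If $b$ is the reduction of a crystalline representation of $\mathrm{Gal}_K$ of Hodge type $(h,0)$, where $K/K_0$ is any finite extension, then*
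$$[K:K_0]\geq p^{s-1}/h .$$

Thus the least degree of a field over which all crystals of type $(h,0)$ lift with that Hodge type lies between $p^{h/4p-2}/h$ and $p^{Ch^4}$. We do not know the true exponent.

Our last theorem concerns several lattices at once. Let $\mathrm{Gr}$ be the Witt vector affine Grassmannian [3, 18], with $\mathrm{Gr}(\mathbb F)=G(K_0)/G(W)$ and base point $o$. Let $G^{\rm sc}$ be the simply connected cover of the derived group and $Z^0$ the maximal central torus.

**Theorem 1.3.** *Suppose that the isogeny $G^{\rm sc}\times Z^0\to G$ is étale. Let $b\in G(K_0)$, let $x=(x_1,\dots,x_l)$ be a tuple in $G(\mathbb Q_p)/G(\mathbb Z_p)$ and $y=(y_1,\dots,y_l)$ a tuple in $G(K_0)/G(W)$. The following are equivalent:*

1. *There are a finite extension $K/K_0$, a crystalline $\rho:\mathrm{Gal}_K\to G(\mathbb Z_p)$ and an identification of its reduction with $b$ such that $\mathrm{red}(x_i)=y_i$ for all $i$.*
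2. *The point $y$ lies in the Zariski closure of $G(W)\cdot x$ in $\mathrm{Gr}^l$.*

The hypothesis holds for $\mathrm{GL}_d$ if $p\nmid d$, for $\mathrm{GSp}_{2g}$ if $p$ is odd, and for simply connected semisimple groups. Condition (2) does not involve $b$. For instance, by the Cartan decomposition, every isogeny of $G$-crystals lifts.

The proof of Theorem 1.1 goes as follows. We deform the crystal, with parameter $z$, to a family which is generically ordinary, and we use the ordinary structure to write down a Kisin module. We then put $z=u^q$ for a large power $q$ of $p$. This makes $z$ almost constant, both for the derivation and for the Galois action. The resulting Kisin module almost satisfies Griffiths transversality, and section 3 shows how to correct it, with estimates independent of $K$. Theorems 1.1, 1.3 and 1.2 are proved in sections 4, 5 and 6.

The idea of lifting through a deformation to the ordinary locus is due to Norman and Oort [15], for polarized abelian varieties. The polynomial $u^q+p^mu$ of section 5 is borrowed from Colmez's proof that algebraic numbers are dense in $B^+_{\rm dR}$ [5]. That density fails for tame extensions and plays no role in Theorem 1.1.

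# 2 Preliminaries

## 2.1 Notations and norms

Let $N$ and $N^-$ be the unipotent radicals of $B$ and of the opposite Borel subgroup, and put $W_n=W/p^n$. Throughout, $\mu$ is dominant with weights in $[-h,h]$, where $h\geq1$ is an integer. The symbol $O(x)$ denotes a quantity bounded by $x$ times a constant depending only on $p$ and $G\subset \mathrm{GL}_d$.

Let $K/K_0$ have degree $e$, with uniformizer $\pi$ and Eisenstein polynomial $E$. Let $\mathfrak S=W[[u]]$ with $\varphi(u)=u^p$, and let $\hat{\mathfrak S}$ be the $E$-adic completion of $\mathfrak S[\frac1p]$. The algebraic closure of $K_0$ in $\hat{\mathfrak S}$ is a copy of $K$, whose elements we call *constants*. The constant $\pi$ is not equal to $u$.

We normalize $|p|=1/p$. Let $\mathcal A\subset\mathcal C$ be the algebras of analytic functions over $K_0$ on the disc $|u|\leq|\pi|$ and on the circle $|u|=|\pi|$, with the norm $|\sum a_iu^i|=\max|a_i||\pi|^i$. The norm of a matrix is the largest norm of an entry. We have $|E|=1/p$. For $i\geq1$, the element $\varphi^i(E)/p$ is a unit of $\mathcal A$, and it has norm $1$, as does its inverse. We give
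$$\mathcal B=\mathcal A/E^{2h}=\hat{\mathfrak S}/E^{2h}$$
the quotient norm. By Weierstrass division, this is the norm of the polynomial representative of degree $<2he$.

## 2.2 Kisin modules with $G$-structure

An element $A\in G(\mathfrak S[\frac1E])$ is the Frobenius matrix of a Kisin module with $G$-structure $M_A$. We say that $A$ has type $\mu$ if $A\in G(\hat{\mathfrak S})\mu(E)G(\hat{\mathfrak S})$. Then $E^hA^{\pm1}$ has entries in $\mathfrak S$, so
$$|\varphi^i(A)^{\pm1}|\leq p^h\qquad(i\geq1).$$

The Kisin module of a crystalline $\rho:\mathrm{Gal}_K\to G(\mathbb Z_p)$ of Hodge type $\mu$ is isomorphic to $M_A$ for some $A$ of type $\mu$ [17, Propositions 4.15, 4.21, 4.22]. (Relative positions in [17] have the opposite sign to our types.) The reduction of $\rho$ is $b=A(0)$. It does not depend on $\pi$ and does not change when $K$ is enlarged [14].

For a matrix $X$, put $P_k(X)=\varphi(X)\varphi^2(X)\cdots\varphi^k(X)$. The identity
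$$P_m(X)P_m(X')^{-1}-P_{m-1}(X)P_{m-1}(X')^{-1}=P_{m-1}(X)\,\varphi^m(XX'^{-1}-1)\,P_{m-1}(X')^{-1}\tag{2.1}$$
shows that the limit
$$Y_A=\lim_m P_m(A)P_m(b)^{-1}$$
exists in $G(\mathcal A)$. The matrix $F_A=AY_Ab^{-1}$ is the unique power series solution of $A\varphi(F)=Fb$ with $F(0)=1$, and $Y_A=\varphi(F_A)$.

**Definition 2.1.** An element $A$ of type $\mu$ is *transversal* if $AY_A\in G(\hat{\mathfrak S})\mu(E)G(K)$.

The set $G(\hat{\mathfrak S})\mu(E)G(K)$ is stable under right multiplication by elements of $G(\hat{\mathfrak S})$ congruent to $1$ modulo $E^{2h}$. Hence only the image of $Y_A$ in $G(\mathcal B)$ matters.

## 2.3 Periods

Let $\mathbf C$ be the completed algebraic closure of $K_0$. Choose compatible roots $\pi^\flat=(\pi^{1/p^j})_j$, generating fields $K_{(j)}$ over $K$, with union $K_\infty$. Embed $\mathfrak S$ in $A_{\inf}$ by $u\mapsto[\pi^\flat]$.

The Gauss norm $|\sum p^i[x_i]|=\max p^{-i}|x_i|$ on $A_{\inf}$ is multiplicative [7, 1.4]. Let $\mathcal F$ be the completion of the fraction field of $A_{\inf}$ for this norm. The group $\mathrm{Gal}_K$ acts on $\mathcal F$ by isometries. There are a norm non-increasing map $\mathcal C\to\mathcal F$ and an equivariant map $B_{\rm cris}\to\mathcal F$.

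Let $A$ have type $\mu$. By Lang's theorem there is a *period matrix* $U\in G(W(\mathbf C^\flat))$ with $A\varphi(U)=U$. It is unique up to right multiplication by $G(\mathbb Z_p)$, and the formula $g(U)=U\rho_A(g)$ defines $\rho_A:\mathrm{Gal}_{K_\infty}\to G(\mathbb Z_p)$.

Let $\mathfrak t\in A_{\inf}\smallsetminus pA_{\inf}$ satisfy $\varphi(\mathfrak t)=E\mathfrak t$. A vector $x$ over $W(\mathbf C^\flat)$ such that $\varphi(x)=Xx$, with $X$ a matrix over $A_{\inf}$, has entries in $A_{\inf}$ (see [8, B.1.8]). Hence $\mathfrak t^hU^{\pm1}$ has entries in $A_{\inf}$. As $|\varphi(\mathfrak t)|\geq p^{-p/(p-1)}$, we get
$$|\varphi(U)^{\pm1}|\leq p^{2h}.\tag{2.2}$$

**Proposition 2.2.** *Let $A$ be transversal of type $\mu$. Then $\rho_A$ extends to a crystalline representation $\mathrm{Gal}_K\to G(\mathbb Q_p)$ of Hodge type $\mu$, given by*
$$g(\Pi)=\Pi\rho_A(g),\qquad \Pi=Y_A^{-1}\varphi(U)\in G(\mathcal F).$$
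*If $\rho_A(\mathrm{Gal}_{K_{(j)}})\subset G(\mathbb Z_p)$ for some $j\geq 0$, the Kisin module of this restriction has matrix $A(u^{p^j})$.*

*Proof.* This is Kisin's theorem written with matrices. In any representation of $G$, the Hodge–Pink lattice of $M_A$ is spanned by the columns of $(AY_A)^{-1}$. It is therefore spanned by those of $\gamma\mu(E)^{-1}$, with $\gamma$ constant. Since $u\frac d{du}$ kills constants, it maps this lattice into $E^{-1}$ times itself, which is Griffiths transversality. By [11] and [13], as recalled in [17, 3.2], $M_A[\frac1p]$ comes from a crystalline representation extending $\rho_A$, compatibly with tensor products.

The comparison isomorphism constructed in the proof of [13, Proposition 2.1.5] identifies the representation with $\varphi^*M_A$ through $\varphi(U)$, and $\varphi^*M_A$ with its fiber at $u=0$ through $Y_A^{-1}$. This gives the formula. The last assertion holds because a Kisin module is determined by its étale $\varphi$-module [13, Proposition 2.1.12]. $\square$

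The element $A=\mu(E)$ is transversal, since $Y_A$ lies in $T$. We write $Y_\mu,U_\mu,\Pi_\mu,\rho_\mu$ for the associated objects, all taken in $T$. We have $|Y_\mu^{\pm1}|\leq1$. The image of $\rho_\mu$ is compact, so it lies in $T(\mathbb Z_p)$.

## 2.4 Arcs

Put $W_n((z))=W_n[[z]][\frac1z]$, with $\varphi(z)=z^p$.

**Lemma 2.3.** *Let $X\subset W_n^a$ be defined by polynomial equations over $W$ of degree $\leq D$ in the $x_i$ and $\sigma(x_i)$. View $X$ as an algebraic set over $\mathbb F$ through the Witt coordinates. Let $f$ be the projection to some of the $x_i$, and let $s$ lie in the closure of $f(X)$. Then the equations, with $\varphi$ in place of $\sigma$, have a solution $x$ over $W_n((z))$ such that:*

1. *$f(x)$ has entries in $W_n[[z]]$ and takes the value $s$ at $z=0$;*
2. *the poles of $x$ have order at most $p^n(2Dp^n)^{an}$.*

*Proof.* In the $an$ Witt coordinates, the equations have degree $\leq Dp^n$. Take an irreducible component of $X$ whose image has $s$ in its closure; we may assume it has positive dimension. Take its closure $\overline X$ in a product of two projective spaces, the first of which compactifies the target of $f$. By Bézout's theorem, $\overline X$ has degree at most $(2Dp^n)^{an}$ in the Segre embedding.

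Choose a point of $\overline X$ above $s$. A general linear section of dimension one through this point has no component in the boundary. A branch of it gives a solution over $W_n(\mathbb F((z_1)))$, and the degree bounds the poles of its Witt coordinates.

Now put $z_1=z^{p^{n-1}}$. Inside the Witt vectors of the perfect closure, with $z$ a Teichmüller representative, we have $W_n(\mathbb F((z_1)))\subset W_n((z))$. Indeed $(a_0,\dots,a_{n-1})=\sum p^i\tilde a_i^{\,p^{n-1-i}}$, where $\tilde a_i\in W_n((z))$ is any lift of $a_i^{1/p^{n-1}}$. This inclusion preserves integrality and the value at $0$, and multiplies the bound on the poles by at most $p^{n-1}$. $\square$

# 3 The correction of almost transversal Kisin modules

The constants in the next proposition do not depend on $K$.

**Proposition 3.1.** *Let $A$ have type $\mu$ and put $b=A(0)$. Let $J\in G(\mathcal A)$ with $J(0)=1$, and let $\eta\in G(\mathcal B)$. Put $\theta=J\varphi(AJb^{-1})^{-1}\in G(\mathcal A)$. Suppose that*
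$$|\theta-1|\leq p^{-m},\qquad|\eta-1|\leq p^{-m},\qquad A\eta J\in G(\hat{\mathfrak S})\mu(E)G(K),$$
*where $m/h$ exceeds a constant depending only on $p$ and $G\subset\mathrm{GL}_d$. Then there is $a\in G(\mathfrak S)$ such that $Aa$ is transversal and*
$$a\equiv1 \bmod p^{m-O(h)}u,\qquad |Y_{Aa}J^{-1}-1|\leq p^{O(h)-m}.$$

*Proof.* Suppose that $Z\in G(\mathcal A)$ lifts $\eta$, that $Z(0)=1$, and that
$$a=Z\,\theta\,\varphi(AZA^{-1})^{-1}=ZJ\,\varphi(AZJb^{-1})^{-1}$$
lies in $G(\mathfrak S)$. Then $F=AZJb^{-1}$ satisfies $Aa\varphi(F)=Fb$ and $F(0)=1$. Thus $Y_{Aa}=a^{-1}ZJ$, so $AaY_{Aa}=AZJ$ and $Aa$ is transversal. We shall find $Z=\exp\xi$, with $\xi\in\mathrm{Lie}(G)\otimes u\mathcal A$, such that $\log a$ is a small polynomial.

Put $\Lambda\xi=\varphi(A\xi A^{-1})$. Let $|\cdot|'$ be the Gauss norm of radius $|\pi|^{2/3}$. Since $2p/3>1$, the function $E$ has constant absolute value $1/p$ on the disc of radius $|\pi|^{2p/3}$. Therefore $\Lambda\xi$ converges on the disc of radius $|\pi|^{2/3}$, and $|\Lambda\xi|'\leq p^{2h}|\xi|$.

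Let $H=6h+3$, and let $\mathrm{pr}:\mathcal A\to uE^H\mathcal A$ be the projection along the polynomials of degree $\leq eH$. By Weierstrass division, $\mathrm{pr}$ has norm $\leq1$ for both radii. Since $|E|=p^{-1/3}|E|'$, we obtain
$$|\mathrm{pr}\,\Lambda\xi|\leq p^{-H/3}|\Lambda\xi|'\leq p^{-1}|\xi|.$$

On the ball $|\xi|\leq p^{-m}$, the Campbell–Hausdorff formula gives
$$\log a=\xi+\log\theta-\Lambda\xi+Q(\xi),$$
where $Q$ takes values in $\mathrm{Lie}(G)\otimes u\mathcal A$, is bounded by $p^{O(h)-2m}$, and has Lipschitz constant at most $p^{O(h)-m}$.

Let $f$ be the representative of $\log\eta$ of degree $<2he$, and put $\xi_0=f-f(0)(E/E(0))^{2h}$. Then $\xi_0$ lifts $\log\eta$, vanishes at $0$, has norm $\leq p^{-m}$, and is killed by $\mathrm{pr}$. The map
$$\xi\mapsto\xi_0+\mathrm{pr}\big(\Lambda\xi-\log\theta-Q(\xi)\big)$$
is a contraction of the ball. Its fixed point lifts $\log\eta$ and satisfies $\mathrm{pr}(\log a)=0$.

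So $\log a$ is a polynomial of degree $\leq eH$, without constant term, of norm $\leq p^{2h-m}$. Its coefficients have absolute value at most $p^{2h+H-m}$. Hence $a\in G(\mathfrak S)$, and both estimates follow. $\square$

# 4 Lifting over tamely ramified fields

We fix a dominant $\nu\leq\mu$ and a crystal of type $\nu$. After $\sigma$-conjugation it is $b=g_0\nu(p)$, with $g_0\in G(W)$. The weights of $\nu$ also lie in $[-h,h]$.

## 4.1 Deformation to the ordinary crystal

**Lemma 4.1.** *There are $x\in G(W[t^{-1}])$, with $x\equiv1\bmod t^{-1}$, and $\gamma_1,\gamma_2\in G(W[t])$ of degree $O(h)$, such that*
$$\nu(t)x(t)=\gamma_1(t)\mu(t)\gamma_2(t).$$

*Proof.* We use the usual affine Grassmannian of $G$ over $W$, with loop variable $t$. The points $\nu(t)x$, for $x$ in the negative loop group with $x\equiv1\bmod t^{-1}$, form an open neighborhood of $\nu(t)$ [6]. In the special fiber, $\nu(t)$ lies in the closure of the $G(\mathbb F[[t]])$-orbit of $\mu(t)$, and $N(\mathbb F[t])\mu(t)$ is dense in this orbit.

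So there is $\gamma_1\in N(W[t])$, with root coordinates of degree $<2h$, such that $\gamma_1\mu(t)$ lies in the open neighborhood modulo $p$. Since $W$ is local, it lies there over $W$. This gives the equation with $\gamma_2\in G(W[[t]])$. The equation shows that $\gamma_2$ is a Laurent polynomial of degree $O(h)$, hence a polynomial. $\square$

For an invertible parameter $\zeta$, we deduce
$$\nu(t)x(t/\zeta)=\Gamma_1(\zeta,t)\,\mu(t)\,\Gamma_2(\zeta,t),\qquad\Gamma_1=\nu(\zeta)\gamma_1(t/\zeta)\mu(\zeta)^{-1},\quad\Gamma_2=\gamma_2(t/\zeta).\tag{4.1}$$
The left side is polynomial in $\zeta$ and equals $\nu(t)$ at $\zeta=0$.

For points $\alpha$ of $N^-$ and $\beta$ of $B$, put
$$\kappa_1(t)=\alpha\cdot\mu(t)\beta\mu(t)^{-1},\qquad\kappa_2(t)=\mu(t)^{-1}\alpha\mu(t)\cdot\beta .$$
Then $\kappa_1(t)\mu(t)=\mu(t)\kappa_2(t)$. Since $\mu$ is dominant, the $\kappa_i$ are polynomial in $t$. In particular $\kappa_i(p)$ makes sense modulo $p^n$.

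**Lemma 4.2.** *The morphism of varieties over $\mathbb F$*
$$\psi:N^-(W_n)\times B(W_n)\to G(W_n),\qquad(\alpha,\beta)\mapsto\kappa_2(p)^{-1}\sigma(\kappa_1(p))$$
*is dominant.*

*Proof.* The source and the target are irreducible of the same dimension, so it suffices to show that the nonempty fiber $\psi^{-1}(1)$ is finite. By uniqueness of the decomposition in the big cell, this fiber is given by
$$\sigma(\alpha)=\mu(p)^{-1}\alpha\mu(p),\qquad\beta=\sigma(\mu(p)\beta\mu(p)^{-1}).$$
Let $G$ split over $\mathbb Z_{p^r}$, and iterate these equations $r$ times. Each root or torus coordinate $w$ then satisfies $\sigma^r(w)=p^jw$ or $w=p^j\sigma^r(w)$, with $j\geq0$. So $w=0$ if $j>0$, and $w\in W_n(\mathbb F_{p^r})$ if $j=0$. $\square$

**Proposition 4.3.** *Let $n\geq h$. There is an integer $1\leq c\leq p^{O(n^2)}$, independent of $b$, for which one can find*

- *$\zeta\in zW[[z]]$, invertible in $W_n((z))$, and $g\in G(W[[z]])$ with $g(0)=g_0$,*
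- *points $y,\alpha,\beta$ of $G,N^-,B$ over $W_n((z))$,*

*such that the elements*
$$C_1=y\,\kappa_1(t)\,\big(g\,\Gamma_1(\zeta,t)\big)^{-1},\qquad C_2=\big(\varphi(y)\,\kappa_2(t)\,\Gamma_2(\zeta,t)\big)^{-1}$$
*of $G(W_n((z))[t])$ are congruent to $1$ modulo $t-p$, and such that $\zeta^{-1},y^{\pm1},\alpha^{\pm1},\beta^{\pm1},C_1,C_2$ have poles of order $\leq c$ in $z$.*

*Proof.* Consider the tuples $(\zeta,g,y,\alpha,\beta)$ over $W_n$, with $\zeta$ a unit, satisfying
$$g\,\Gamma_1(\zeta,p)=y\,\kappa_1(p),\qquad\sigma(y)\,\kappa_2(p)\,\Gamma_2(\zeta,p)=1 .$$
Adding the inverses as variables, they are defined by equations of degree $O(h)$ in $O(1)$ variables. Eliminating $y$, we see that a pair $(\zeta,g)$ occurs if and only if $\Gamma_2(\zeta,p)\sigma(g\Gamma_1(\zeta,p))$ lies in the image of $\psi$.

By Lemma 4.2, for each unit $\zeta$ this holds for a dense set of $g$. Hence $(0,g_0)$ lies in the closure of the set of pairs which occur. Apply Lemma 2.3, and lift $\zeta$ and $g$ to $W[[z]]$ with the required values at $0$, using the smoothness of $G$. The $C_i$ are polynomials of degree $O(h)$ in the other data, so they satisfy a bound of the same form. $\square$

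Put $A_1(z,t)=g\,\nu(t)x(t/\zeta)\in G(W[[z]][t^{\pm1}])$. By (4.1), the matrices $t^hA_1^{\pm1}$ are polynomial in $t$, and
$$A_1(0,p)=b,\qquad C_1A_1C_2=y\,\mu(t)\,\varphi(y)^{-1}\quad\text{over }W_n((z))[t^{\pm1}].\tag{4.2}$$
We write $b_z=A_1(z,p)$ for the resulting family of crystals.

## 4.2 The Kisin module

From now on $K$ is tame. We may choose $\pi$ so that $E=u^e+p$. We take $n=p^k$ with $k\geq1$, and assume that
$$\frac n{hk}\quad\text{and}\quad\frac{\log e}{hn^2}\quad\text{exceed suitable constants depending only on }p\text{ and }G\subset\mathrm{GL}_d.\tag{4.3}$$
Let $q$ be the largest power of $p$ with $2cp^{k+1}q\leq e$. Then $e/q\leq p^{O(n^2)}$. We substitute
$$z=u^q,\qquad t=E .$$
Note that $|\varphi^i(z^{-c})|\leq p^{1/2}$ for $0\leq i\leq k+1$.

Since $t-p$ becomes $u^e$, each $C_i$ becomes an element of $G(\mathfrak S/p^n)$ congruent to $1$ modulo $u^{e-cq}$. By smoothness it lifts to $\tilde C_i\in G(\mathfrak S)$ with the same congruence. Define
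$$A=\tilde C_1\,A_1(u^q,E)\,\tilde C_2\in G(\mathfrak S[\tfrac1E]).$$
By construction and (4.2),
$$A(0)=b,\qquad E^hA\equiv p^hb_z\bmod u^{\lceil e/2\rceil},\qquad A\equiv y\,\mu(E)\,\varphi(y)^{-1}\bmod p^n.\tag{4.4}$$

We now convert congruences into estimates, using the fact that an element of $z^{-j}\mathfrak S$ which vanishes modulo $p^n$ has norm at most $p^{-n}|z|^{-j}$.

Lift $\zeta^{-1},y^{\pm1},\alpha^{\pm1},\beta^{\pm1}$ to matrices over $z^{-c}W[[z]]$. View them as functions of $z$ on the annulus $|\pi|^{qp^{k+1}}\leq|z|\leq|\pi|^q$, where they have norm at most $p^{1/2}$. They satisfy the equations of $G,N^-,B$ up to $p^{O(1)-n}$. These groups are smooth and affine, so Newton's method gives points $\tilde y,\tilde\alpha,\tilde\beta$ of $G,N^-,B$ over the annulus, within $p^{O(1)-n}$ of the lifts. We write $\tilde\kappa_i$ for the elements formed from $\tilde\alpha,\tilde\beta$. For $i\leq k+1$ we have $\varphi^i(\tilde y)\in G(\mathcal C)$ and $|\varphi^i(\tilde y)^{\pm1}|\leq p$.

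Likewise $\zeta$ is invertible on the annulus, with inverse within $p^{O(1)-n}$ of the chosen lift. It is therefore a unit in $\hat{\mathfrak S}$, and $A$ has type $\mu$ by (4.1).

For matrices over $\mathcal C$, $\mathcal B$ or $\mathcal F$, we write
$$X\approx X'\quad\text{if}\quad|X-X'|\leq p^{O(hk)-n}.$$
This relation is preserved under multiplication by a matrix of norm at most $p^{O(hk)}$.

**Proposition 4.4.** *There is a factorization in $G(\mathcal C)$*
$$Y_A=R\,\varphi(\tilde y)\,Y_\mu\,S,$$
*where $R\approx1$, and $S$ is a Laurent series in $z$ with $|S^{\pm1}|\leq p^{O(hn^2)}$.*

*Proof.* Let $Y_z=\lim P_m(b_z)P_m(b)^{-1}$, a power series in $z$. By (2.1), the $m$-th successive difference has norm at most $p^{2hm-p^mq/e}$. The same holds for the inverse. Since $e/q\leq p^{O(n^2)}$, we get $|Y_z^{\pm1}|\leq p^{O(hn^2)}$, and a fortiori the same bound for $\varphi^k(Y_z)^{\pm1}$.

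The second relation of (4.4) gives $|\varphi^i(Ab_z^{-1}-1)|\leq p^{2h-p^i/2}$ for $i\geq1$. Apply $\varphi^k$ to (2.1), with $X=A$ and $X'=b_z$. The $m$-th difference then has norm at most $p^{2hm-p^mn/2}\leq p^{2h-n}$. Therefore
$$\varphi^k(Y_A)\varphi^k(Y_z)^{-1}\approx1 .$$
In the same way $\varphi^k(Y_\mu)\approx1$, so that $P_k(\mu(E))\approx Y_\mu P_k(\mu(p))$.

By the third relation of (4.4), for $1\leq i\leq k$ the matrix $\varphi^i(A)$ is within $p^{O(h)-n}$ of $\varphi^i(\tilde y)\varphi^i(\mu(E))\varphi^{i+1}(\tilde y)^{-1}$. Multiplying these $k$ relations, we find
$$P_k(A)\approx\varphi(\tilde y)\,Y_\mu\,P_k(\mu(p))\,\varphi^{k+1}(\tilde y)^{-1}.$$
Since $Y_A=P_k(A)\varphi^k(Y_A)P_k(b)^{-1}$, the proposition holds with
$$S=P_k(\mu(p))\,\varphi^{k+1}(\tilde y)^{-1}\,\varphi^k(Y_z)\,P_k(b)^{-1}.\qquad\square$$

The matrix $S$ may be large, but it is almost constant. First note that $u^{-1}=-p^{-1}u^{e-1}\sum_{i<2h}(E/p)^i$ has norm at most $|\pi|^{-1}$ in $\mathcal B$. So the map $\mathcal C\to\mathcal B$ does not increase norms.

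**Lemma 4.5.** *Let $\epsilon$ be an element of $\mathcal B$ or of $\mathcal F$ with $|\epsilon|\leq2h/q$, and put $S'=S(z(1+\epsilon))$. Then $S'S^{-1}\approx1$ and $SS'^{-1}\approx1$.*

*Proof.* We have $|(1+\epsilon)^i-1|\leq|\epsilon|$ for all $i\in\mathbb Z$. Both matrices are therefore within $|S||S^{-1}||\epsilon|\leq p^{O(hn^2)}/e$ of $1$. This is at most $p^{-n}$ by (4.3). $\square$

## 4.3 Griffiths transversality

**Proposition 4.6.** *There is a transversal $A'$ of type $\mu$ such that*
$$A'(0)=b,\qquad A'\equiv A\bmod p^{n-O(hk)},\qquad Y_{A'}Y_A^{-1}\approx1 .$$

*Proof.* The constant $\pi\in\mathcal B$ equals $u(1-E/p)^{-1/e}$. Hence $\pi^q=z(1+\epsilon)$, with
$$\epsilon=\sum_{0<i<2h}\binom{-q/e}{i}(-E/p)^i .$$
Since $p\nmid e$, we have $|\epsilon|\leq2h/q$. By Lemma 4.5, the constant matrix $\overline S=S(\pi^q)\in G(K)$ satisfies $\overline SS^{-1}\approx1$ over $\mathcal B$.

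Put $D=\tilde\kappa_2(E)\,\Gamma_2(\zeta,E)\,\tilde C_2\,\varphi(\tilde y)$. The definition of $C_2$ shows that $D\approx1$. By (4.1) and the identity $\mu(E)\tilde\kappa_2(E)=\tilde\kappa_1(E)\mu(E)$, we have
$$A\in G(\hat{\mathfrak S})\,\mu(E)\,D\,\varphi(\tilde y)^{-1}.$$
Define
$$\eta=\varphi(\tilde y)\,D^{-1}\,Y_\mu\,\overline SS^{-1}\,Y_\mu^{-1}\,\varphi(\tilde y)^{-1}R^{-1}\in G(\mathcal B).$$
Then $\eta\approx1$. By Proposition 4.4, and because $Y_\mu$ commutes with $\mu(E)$,
$$A\eta Y_A\in G(\hat{\mathfrak S})\,\mu(E)\,Y_\mu\overline S=G(\hat{\mathfrak S})\,\mu(E)\,\overline S .$$
Apply Proposition 3.1 with $J=Y_A$, for which $\theta=1$, and put $A'=Aa$. $\square$

## 4.4 The Galois action

By Proposition 2.2, $A'$ defines a crystalline representation $\rho=\rho_{A'}$ with values in $G(\mathbb Q_p)$. So far, the standard lattice is only known to be stable under $\mathrm{Gal}_{K_\infty}$.

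**Proposition 4.7.** *For a suitable period matrix, $\rho(\tau)\approx\rho_\mu(\tau)$ for every $\tau\in\mathrm{Gal}_K$.*

*Proof.* By (4.4) and Proposition 4.6, the matrix $yU_\mu$ solves $A'\varphi(U)=U$ modulo $p^{n'}$, with $n'=n-O(hk)$. Two solutions modulo $p^{n'}$ differ by an element of $G(\mathbb Z/p^{n'})$. We may therefore choose $U\equiv yU_\mu\bmod p^{n'}$.

Let $y_0$ be the lift of $y$ to $z^{-c}W[[z]]$ chosen above. The entries of $z^c\mathfrak t^h(U-y_0U_\mu)$ lie in $A_{\inf}\cap p^{n'}W(\mathbf C^\flat)=p^{n'}A_{\inf}$. Applying $\varphi$, we get $\varphi(U)\approx\varphi(\tilde y)\varphi(U_\mu)$ over $\mathcal F$.

Write $Y_{A'}=R'\varphi(\tilde y)Y_\mu S$, with $R'\approx1$. Using (2.2), we find
$$\Pi=Y_{A'}^{-1}\varphi(U)=S^{-1}\,\Pi_\mu\,Q,\qquad Q=\varphi(U_\mu)^{-1}\varphi(\tilde y)^{-1}R'^{-1}\varphi(U)\approx1 .$$
Consequently
$$\rho(\tau)=\Pi^{-1}\tau(\Pi)=Q^{-1}\cdot\Pi_\mu^{-1}\,S\tau(S)^{-1}\,\Pi_\mu\cdot\rho_\mu(\tau)\cdot\tau(Q).$$

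We have $\tau(u)=[\varepsilon]u$, where $\varepsilon=(1,\dots)$ is a compatible system of $p$-power roots of unity. Then $|[\varepsilon]-1|\leq1/p$, so $|[\varepsilon]^q-1|\leq1/q$. Lemma 4.5 gives $S\tau(S)^{-1}\approx1$. The result follows, since $|\Pi_\mu^{\pm1}|\leq p^{2h}$ and $\tau$ is an isometry. $\square$

## 4.5 The main result

*Proof of Theorem 1.1.* The condition is necessary by [17, Proposition 4.24].

Conversely, let $n=p^k$ be the least power of $p$ with $n\geq C_0h^{3/2}$. Since $k=O(n^{1/3})$, we have $hk=O(C_0^{-2/3}n)$. For a large constant $C_0$, the first condition of (4.3) holds, and all the errors $p^{O(hk)-n}$ above are at most $p^{-h}$. With $C_0$ fixed, $hn^2=O(h^4)$. So the second condition of (4.3) holds for $e\geq p^{Ch^4}$, with $C$ large.

By Proposition 4.7, $\rho(\tau)-\rho_\mu(\tau)$ has entries in $p^h\mathbb Z_p$ for all $\tau$. Thus $\rho$ takes values in $G(\mathbb Q_p)\cap\mathrm{GL}_d(\mathbb Z_p)=G(\mathbb Z_p)$, and it is congruent to $\rho_\mu$ modulo $p^h$. By Proposition 2.2, it is crystalline of Hodge type $\mu$ with Kisin module $M_{A'}$. Its reduction is $A'(0)=b$. $\square$

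# 5 The reduction map on finite sets of lattices

## 5.1 Approximation of arbitrary Kisin modules

If wild ramification is allowed, every Kisin module can be approximated by a transversal one.

**Proposition 5.1.** *Let $E_0\in W[v]$ be Eisenstein, let $A_0\in G(W[[v]][\frac1{E_0}])$ have type $\mu$, and let $n\geq1$. Take $m$ large, then $q$ a large power of $p$, and put $f=u^q+p^mu$ and $E=E_0(f)$. Then there is a transversal $A'\in G(\mathfrak S[\frac1E])$ of type $\mu$ with*
$$A'(0)=A_0(0),\qquad A'\equiv A_0(u^q)\bmod p^n .$$

*Proof.* An index $0$ refers to the objects attached to $E_0$ and $A_0$. The polynomial $E$ is Eisenstein and $|f|=|\pi_0|$. So substitution of $f$ for $v$ gives norm non-increasing maps $\mathcal A_0\to\mathcal A$ and $\mathcal B_0\to\mathcal B$. We apply Proposition 3.1 to $A=A_0(f)$ and $J=Y_0(f)$.

Since $Y_0(v)=F_0^\sigma(v^p)$, we have
$$\theta=F_0^\sigma\big(f(u)^p\big)\,F_0^\sigma\big(f(u^p)\big)^{-1}.$$
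The series $F_0^{\pm1}$ converge on the disc of radius $|\pi_0|^p$, and $f(u)^p\equiv f(u^p)\bmod p^m$. Hence $\theta\to1$ as $m\to\infty$, uniformly in $q$.

Next we show that $f$ is close to the constant $\pi^q$ in $\mathcal B$. The element $f-\pi_0$ is the image of $v-\pi_0\in\mathcal B_0$. So its norm is at most a number $c_0$ independent of $m$ and $q$. The element $\epsilon=u-\pi\in E\mathcal B$ satisfies $f(u-\epsilon)=\pi_0$, that is,
$$\epsilon=p^{-m}\Big(f-\pi_0+\sum_{0<i<2h}\binom qi u^{q-i}(-\epsilon)^i\Big).$$
By Hensel's lemma it is the only solution in $E\mathcal B$. The binomial coefficients have absolute value at most $2h/q$. So for fixed $m$ and large $q$, the right side is a contraction of the ball $|\epsilon|\leq p^mc_0$ in $E\mathcal B$. Thus $u-\pi$ lies in this ball, and $|u^q-\pi^q|\to0$ as $q\to\infty$. In particular $|f-\pi^q|\leq p^{-m}$ for $q$ large.

We can write $A_0\in G(\hat{\mathfrak S}_0)\mu(E_0)g$ with $g\in G(K_0[v])$. Indeed, an element of $G(\hat{\mathfrak S}_0)$ lies in a Weyl translate $BN^-w$ of the big cell. Its component in $B$ can be moved to the left of $\mu(E_0)$. Its component in $N^-$ only matters modulo $E_0^{2h}$, so it can be taken polynomial.

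Put $S=gY_0\in G(\mathcal A_0)$ and
$$\eta=g(f)^{-1}\,S(\pi^q)\,Y_0(f)^{-1}\in G(\mathcal B).$$
Then $A\eta J\in G(\hat{\mathfrak S})\mu(E)S(\pi^q)$, and $S(\pi^q)\in G(K)$. Moreover $|S(\pi^q)-S(f)|\leq|S|\,p^{-m}/|\pi_0|$, so $\eta$ is as close to $1$ as we wish. Proposition 3.1 gives $A'=Aa$. $\square$

## 5.2 The reduction as a specialization

**Lemma 5.2.** *Let $\rho:\mathrm{Gal}_K\to G(\mathbb Z_p)$ be crystalline, with Kisin module $M_A$ and period matrix $U$. Let $x\in G(\mathbb Q_p)/G(\mathbb Z_p)$ be fixed by $\mathrm{Gal}_K$. Then $\mathrm{red}(x)$ is the specialization of $U\cdot x\in\mathrm{Gr}(\mathbf C^\flat)=\mathrm{Gr}(\mathcal O_{\mathbf C^\flat})$.*

*Proof.* The Kisin module of $x$ is a trivial $G$-torsor over $\mathfrak S$, identified with $M_A$ after inverting $p$. So it is $gM_A$ for some $g\in G(\mathfrak S[\frac1p])$. The image of $g$ in $G(A_{\inf}[\frac1p])$ defines a point of $\mathrm{Gr}(\mathcal O_{\mathbf C^\flat})$ with special fiber $g(0)o=\mathrm{red}(x)$. Over $W(\mathbf C^\flat)$, the Kisin module of a lattice is the scalar extension of that lattice. Hence the generic fiber is $U\cdot x$. $\square$

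*Proof of Theorem 1.3.* If (1) holds, enlarge $K$ so that all $x_i$ are fixed. Since $U\in G(W(\mathbf C^\flat))$, Lemma 5.2 gives (2).

Assume (2). By the hypothesis on $G$, the group $G(W)$ is generated by the image of $G^{\rm sc}(W)$ and by $Z^0(W)$, which acts trivially on $\mathrm{Gr}$. So $y$ lies in the closure of $G^{\rm sc}(W)\cdot x$. Choose $n$ such that the $n$-th congruence subgroup of the positive loop group fixes $x$. The argument of Lemma 2.3, followed by the extraction of a $p$-power root of the parameter, gives $w\in G^{\rm sc}(W_n((v)))$ such that $w\cdot x$ specializes to $y$ at $v=0$.

Let $e_0$ be the degree of $G^{\rm sc}\times Z^0\to G$. Put $E_0=v^{e_0}+p$ and $R_0=W[[v]][\frac1{E_0}]$. Write $b=b_1\tau\lambda(p)$, with $b_1\in G^{\rm sc}(K_0)$, $\tau\in T(W)$ and $\lambda\in X_*(T)$. Modulo $p$ we have $\tau\lambda(E_0)=\tau\lambda(v)^{e_0}$, which lifts to $G^{\rm sc}\times Z^0$. The isogeny being étale, we get
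$$\tau\lambda(E_0)\equiv\tau_1\tau_2\bmod p^n,\qquad\tau_1\in G^{\rm sc}(W_n((v))),\quad\tau_2\in Z^0(W_n((v))).$$

The ideals $(p^n)$ and $(v)$ of $R_0$ are comaximal, and their quotients $W_n((v))$ and $K_0$ are local rings. The points of the split group $G^{\rm sc}$ over a local ring are generated by the root subgroups. So there is $A_1\in G^{\rm sc}(R_0)$ with $A_1(0)=b_1$ and $A_1\equiv w\varphi(w)^{-1}\tau_1^{-1}\bmod p^n$. Then $A_0=A_1\tau\lambda(E_0)$ satisfies
$$A_0(0)=b,\qquad A_0\equiv w\,\varphi(w)^{-1}\tau_2\bmod p^n .$$

Let $A'$ be given by Proposition 5.1. By Lang's theorem for $Z^0$, it has a period matrix
$$U\equiv w(u^q)\,U_Z\bmod p^n,\qquad U_Z\in Z^0(W_n(\mathbf C^\flat)).$$
The group $\mathrm{Gal}_{K_\infty}$ fixes $w(u^q)$. So it acts through $Z^0$ modulo $p^n$, and it fixes $o$ and $x$. The stabilizer of $o$ and $x$ in $\mathrm{Gal}_K$ is open, hence contains $\mathrm{Gal}_{K_{(j)}}$ for some $j$.

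By Proposition 2.2, the restriction of $\rho_{A'}$ to this subgroup has reduction $b$ and period matrix $U$. Since $U\cdot x=w(u^q)\cdot x$ specializes to $y$, Lemma 5.2 gives (1). $\square$

# 6 A particular case: crystals of rank two

In this section $K$ is an arbitrary finite extension of $K_0$, and $\mathrm{val}(p)=1$.

## 6.1 An integral connection

Let $\Omega$ be the $\mathfrak S$-module of all sums
$$\sum_{i\geq0}c_i\,\omega_i,\qquad c_i\in\mathfrak S,\quad\omega_i=\frac{u^{p^i-1}du}{\varphi^i(E)} .$$
These are meromorphic forms on the open unit disc, with at most simple poles at the roots of the $\varphi^i(E)$. We have $du=E\omega_0$ and $\varphi^*\omega_i=p\,\omega_{i+1}$. The next lemma is a variant of the construction of Kisin's connection from the prismatic descent datum in [4, section 7].

**Lemma 6.1.** *Let $A$ be the Frobenius matrix of the Kisin module of a crystalline lattice. There is a matrix $\Xi$ with entries in $\Omega$ such that $dA+\Xi A=A\,\varphi^*\Xi$.*

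*Proof.* By [4, Theorem 1.2 and Example 2.6], the Kisin module carries a Frobenius-equivariant descent isomorphism over
$$\mathfrak S^{(1)}=W[[u_1,u_2]]\Big\{\frac{u_2-u_1}{E(u_1)}\Big\}^\wedge_{(p,E)},$$
which is the identity on the diagonal.

Let $P=\mathfrak S\oplus\Omega$, with $\Omega^2=0$. It has no $p$-torsion and $\varphi^*\Omega\subset p\Omega$, so $(\varphi,\varphi^*)$ makes it a $\delta$-ring. It is $(p,E)$-adically complete. Indeed, $\Omega$ is a quotient of $\prod_i\mathfrak S$, and it is separated because its truncations modulo powers of $u$ in $K_0[[u]]du$ are finitely generated $\mathfrak S$-modules.

The assignment $u_1\mapsto u$, $u_2\mapsto u+du$ defines a map of $\delta$-rings $W[[u_1,u_2]]\to P$. Since $du=E\omega_0$, it extends to $\mathfrak S^{(1)}$. The descent isomorphism then becomes a connection with values in $\Omega$ which commutes with Frobenius. We take its matrix. $\square$

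## 6.2 The lower bound

*Proof of Theorem 1.2.* Let $M$ be the Kisin module of a lift. Modulo $(p,u)$, its Frobenius is nonzero because $b$ has type $(h,0)$, and nilpotent because $s>0$. So $M$ has a basis of the form $(m,\varphi(m))$, in which
$$A=\begin{pmatrix}0&wE^h\\1&a\end{pmatrix},\qquad w\in\mathfrak S^\times,\quad a\in\mathfrak S .$$
The Newton polygon of $A(0)$ shows that $\mathrm{val}(a(0))=s$.

Write $\Xi=\begin{pmatrix}\alpha&\beta\\\gamma&\delta\end{pmatrix}$. Three entries of the equation of Lemma 6.1 read
$$\beta=wE^h\varphi^*\gamma,\qquad\delta=\varphi^*\alpha+a\,\varphi^*\gamma,\tag{6.1}$$
$$da+a(\delta-\varphi^*\delta)=\varphi^*\beta-wE^h\gamma .\tag{6.2}$$
Multiplying the equation by $A^{-1}$ and taking the trace gives $d\log(wE^h)+\alpha+\delta=\varphi^*(\alpha+\delta)$. By (6.1), the forms $\beta$ and $\delta$ have no pole at the roots of $E$. So $\alpha$ has residue $-h$ at these roots.

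Suppose, for a contradiction, that $peh<p^s$. Then $s\geq2$. The usual bound for the different shows that $\mathfrak d=\mathrm{val}(E'(\pi))$ satisfies
$$\mathfrak d<1+\log_pe<s-\log_ph<s-1.\tag{6.3}$$

*The residue at a point.* Let $\pi_1$ be a root of $\varphi(E)$, which is Eisenstein of degree $pe$, and let $r$ be the residue of $\delta$ at $\pi_1$. The residue of $\omega_1$ at $\pi_1$ has valuation $-1-\mathfrak d$. The forms $\varphi^*\beta$ and $\varphi^*\delta$ are regular at $\pi_1$, the residue of $\varphi^*\alpha$ is $-h$, and $\mathrm{val}(E(\pi_1))=1/p$. Taking residues in (6.1) and (6.2), we get
$$\mathrm{val}(r+h)\geq\mathrm{val}(a(\pi_1))-\mathfrak d,\qquad\mathrm{val}(a(\pi_1))+\mathrm{val}(r)\geq\frac hp-1-\mathfrak d .\tag{6.4}$$
If $\mathrm{val}(a(\pi_1))\geq2s$, the first inequality gives $\mathrm{val}(r+h)\geq s$. Otherwise, since $h/p\geq4s$, the second gives $\mathrm{val}(r)\geq s$.

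*The residue along a circle.* Choose an irrational $\lambda$ with $\frac2{3p}<\lambda<\frac1p$. Consider Laurent series converging at the radius $\mathrm{val}(u)=\lambda/e$, with the Gauss valuation $\mathrm{val}_\lambda$. Inside this circle, $\varphi^*\delta$ has no pole, and the only possible poles of $\delta$ are the conjugates of $\pi_1$.

Let $j\geq0$ be the index of the dominant term of $a$, so that $da/a$ has residue $j$ along the circle. We have $j\lambda/e\leq\mathrm{val}_\lambda(a)\leq s$, whence
$$0\leq j<peh<p^s .$$
For every form in $\Omega$, the coefficient of $du/u$ has $\mathrm{val}_\lambda\geq-1$. Moreover $\mathrm{val}_\lambda(E)=\lambda$ and $\mathrm{val}_\lambda(\varphi(E))=p\lambda$. Divide (6.2) by $a$ and take residues along the circle. Using the formula for $\beta$ in (6.1), we obtain
$$\mathrm{val}\big(j+\mathrm{Tr}_{K_0(\pi_1)/K_0}(r)\big)\geq h\lambda-1-s\geq s .$$

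If $\mathrm{val}(r+h)\geq s$, this gives $j\equiv peh\bmod p^s$, which is impossible. So $\mathrm{val}(r)\geq s$. Then $p^s$ divides $j$, and $j=0$. The constant term of $a$ is thus dominant, and $\mathrm{val}(a(\pi_1))=s$. The first inequality of (6.4), together with (6.3), now gives
$$\mathrm{val}(h)\geq s-\mathfrak d>\log_ph,$$
which is absurd. Hence $peh\geq p^s$. $\square$

*Remark.* An upper bound on $s$ of the order of $h/p$ is to be expected. For two-dimensional representations of $\mathrm{Gal}_{\mathbb Q_p}$ whose slopes are larger than about $h/p$, Bergdall and Levin [1] construct Kisin modules whose reduction has type $(h,0)$.
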